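# Every shock of the Korteweg–de Vries–Burgers equation is stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The traveling fronts of the KdV–Burgers equation form, up to symmetry, a one-parameter family indexed by the relative dispersion ν. They oscillate when |ν| > 1/4. Their stability was known for |ν| ≤ 3.9, in most of that range by a computer-assisted proof. We prove that for every ν the front is spectrally stable, and is asymptotically stable under small L² perturbations. The proof uses no computer assistance. It rests on an exact flux identity for the adjoint eigenvalue problem, inherited from the KdV hierarchy.

## 1. Introduction

Consider

$$u_t+uu_x=u_{xx}+\nu u_{xxx}.\tag{1.1}$$

For every ν there is a stationary front with limits ±1 at ∓∞, unique up to translation. It is monotone if |ν| ≤ 1/4, and otherwise oscillates about one end state (Bona and Schonbek [2]).

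Every shock of $u_t+uu_x=\mu u_{xx}+\delta u_{xxx}$ with μ > 0 and end states $u_->u_+$ reduces to this front, with $\nu=\delta(u_--u_+)/(2\mu^2)$. Large |ν| therefore corresponds to strong shocks or weak viscosity. In that regime the front is an undular bore, a long train of waves of large amplitude.

### Previous results

- Pego [15] proved stability of the monotone fronts. Khodja [10] and Naumkin and Shishmarev [13] treated fronts close to the monotone range.
- Barker, Bronski, Hur and Yang [1] proved asymptotic stability, even under large perturbations, for |ν| ∈ [0, 1/4] ∪ [0.2533, 3.9]. The second interval relies on validated numerics.
- Chen, Eun, Kang and Shen [4] gave an analytic proof for 1/4 < |ν| < 1/2, also for large perturbations. They describe the stability of oscillatory shocks as a major open problem.

The known range is thus |ν| ≤ 3.9; see the recent account in [3]. Howard and Zumbrun [8] showed that a spectral condition implies nonlinear stability under localized perturbations. Such a condition is not automatic: for higher power nonlinearities, Pego, Smereka and Weinstein [16] found numerically that oscillatory fronts can lose stability through complex eigenvalues.

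Howard [7, §6.2] studied (1.1) with a generalized Maslov index. For ν > 1/4 he found infinitely many conjugate points, and the index does not exist. From their cancellation and from numerics, he suggested that the oscillatory fronts might nevertheless be spectrally stable. We prove that they all are.

### New results

The case ν = 0 is Burgers' equation, and $u(x)\mapsto-u(-x)$ reverses the sign of ν. So let ν > 0. Rescaling x and t by √ν gives

$$u_t+uu_x=\varepsilon u_{xx}+u_{xxx},\qquad \varepsilon=\nu^{-1/2}.\tag{1.2}$$

The front U solves

$$U''+\varepsilon U'=\tfrac12(U^2-1),\qquad U(\mp\infty)=\pm1.$$

It connects a hyperbolic saddle to a hyperbolic sink, so it converges exponentially at both ends. It is decreasing for ε ≥ 2 and oscillates about −1 for ε < 2.

The linearized operator and its integrated form are

$$\mathcal Lv=(v''+\varepsilon v'-Uv)',\qquad \mathcal Aw=w'''+\varepsilon w''-Uw'.$$

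They satisfy $\mathcal L\partial_x=\partial_x\mathcal A$. Let $L^2_\alpha$ be the space with norm $\|w\|_\alpha=\|\cosh(\alpha x)w\|_{L^2}$, and let $H^3_\alpha$ be the corresponding Sobolev space.

**Theorem 1 (spectral and linear stability).** *Let ε > 0 be arbitrary.*

*(a) The spectrum of $\mathcal L$ on $L^2(\mathbb R)$ is contained in $\{\operatorname{Re}\lambda<0\}\cup\{0\}$.*

*(b) For every sufficiently small α > 0 there are C, γ > 0 such that $\|e^{t\mathcal A}w\|_\alpha\le Ce^{-\gamma t}\|w\|_\alpha$ for all t ≥ 0.*

**Theorem 2 (nonlinear stability).** *For every ε > 0 there are δ, C > 0 with the following property. If $\|u_0-U\|_{L^2}\le\delta$, then (1.2) has a unique global solution with*

$$u-U\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1).$$

*There is a $C^1$ shift X(t), with X(0) = 0, such that $v(\cdot,t)=u(\cdot+X(t),t)-U$ satisfies*

$$\sup_{t\ge0}\|v\|_{L^2}^2+\int_0^\infty\big(\|v_x\|_{L^2}^2+\dot X^2\big)\,dt\le C\|u_0-U\|^2_{L^2},\qquad \lim_{t\to\infty}\|v(t)\|_{L^2}=0 .$$

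Theorem 1 excludes complex as well as real unstable eigenvalues. Theorem 2 requires no weight, zero-mass condition or extra regularity. Unlike the results of [1, 4], it concerns small perturbations, and its constants depend on ε. We do not address large perturbations when |ν| > 3.9.

### Method

By continuation in ε, it suffices to exclude eigenvalues on the imaginary axis. To an adjoint eigenfunction we attach a quadratic flux F, which vanishes at ±∞. Its derivative contains only one indefinite term. We show that F becomes positive by a definite amount across the leading edge of the front, and that the entire oscillatory tail cannot take that amount away. This is a contradiction.

For ε = 0, the flux is a conserved quantity produced by the Lenard recursion operator of KdV. The use of higher KdV invariants in stability proofs goes back to work on multisolitons and periodic waves [11, 14]. We also use the standard devices of integrated variables [6, 15] and exponential weights [18].

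## 2. Reduction to an ordinary differential equation

Let ε range over a compact set $\mathcal I\subset(0,\infty)$. Take α > 0 so small that $6\alpha\le\varepsilon$ and $4\alpha^2+2\alpha\varepsilon<1$ on $\mathcal I$. Consider $\mathcal A$ on $L^2_\alpha$ with domain $H^3_\alpha$.

**Lemma 3.**

*(i) There is R, uniform on $\mathcal I$, such that $(\lambda-\mathcal A)^{-1}$ exists and is uniformly bounded for Re λ ≥ 0, |λ| ≥ R.*

*(ii) $\mathcal A$ generates a $C_0$ semigroup, and $\lambda-\mathcal A$ is Fredholm of index zero for Re λ ≥ 0.*

*(iii) $0\notin\sigma(\mathcal A)$.*

*(iv) If $\lambda\in\sigma(\mathcal A)$ and Re λ ≥ 0, then*

$$z'''-\varepsilon z''-Uz'=-\bar\lambda z\tag{2.1}$$

*has a nonzero solution that decays exponentially, with its derivatives, at both ends.*

*Proof.* (i) Conjugation by cosh(αx) turns $\mathcal A$ into $B+b_2\partial^2+b_1\partial+b_0$ on L². Here $B=\partial^3+\varepsilon\partial^2$, the $b_j$ are bounded, and $|b_2|\le3\alpha$.

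For Re λ ≥ 0, the symbol of λ − B has modulus at least $\max\{\varepsilon\xi^2,\ |\lambda|-|\xi|^3-\varepsilon\xi^2\}$. Hence $\|b_2\partial^2(\lambda-B)^{-1}\|\le1/2$, and $\|(\lambda-B)^{-1}\|_{L^2\to H^1}\to0$ as |λ| → ∞. A Neumann series gives (i).

(ii) With $\rho=\cosh^2(\alpha x)$,

$$2\operatorname{Re}\int\rho\,\bar w\,\mathcal Aw=\int(3\rho'-2\varepsilon\rho)|w'|^2+\int\big(-\rho'''+\varepsilon\rho''+(U\rho)'\big)|w|^2 .$$

The first coefficient is negative. The second, divided by ρ, tends to $\mp8\alpha^3+4\varepsilon\alpha^2-2\alpha<0$ at ±∞. So $\mathcal A-\chi_0+\delta_0$ is dissipative for some $\chi_0\in C_c^\infty$ and $\delta_0>0$. By the argument in (i) it is maximal dissipative. Since multiplication by $\chi_0$ is bounded on $L^2_\alpha$ and compact from $H^3_\alpha$ to $L^2_\alpha$, (ii) follows.

(iii) If $\mathcal Aw=0$, then w′ and U′ both solve $v''+\varepsilon v'-Uv=0$. Their Wronskian is a multiple of $e^{-\varepsilon x}$ and vanishes at −∞, so w′ = cU′. Then $0=\int w'=-2c$, and w = 0.

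(iv) By (ii) there is h ≠ 0, with $h/\cosh(\alpha x)\in L^2$, that annihilates the range of $\lambda-\mathcal A$. That is,

$$-(h''-\varepsilon h'-Uh)'=\bar\lambda h.\tag{2.2}$$

Local estimates for this ODE give $(h,h',h'')=O(e^{\alpha|x|})$.

At ±∞ the characteristic equation is $-\kappa^3+\varepsilon\kappa^2\mp\kappa=\bar\lambda$. For $\kappa=\pm s+i\xi$ with 0 ≤ s ≤ α, its left side has real part

$$-(\varepsilon\mp3s)\xi^2-s(1-\varepsilon s\pm s^2).$$

This is negative unless κ = 0, and λ ≠ 0 by (iii). So there is no root in these strips. By the persistence of exponential dichotomies [5], h and its derivatives decay exponentially.

Now put $z=-(h''-\varepsilon h'-Uh)/\bar\lambda$. Then z′ = h, and z solves (2.1). ∎

Call a solution as in (iv) *localized*. The core of the paper consists of the next two statements.

**Proposition 4.** *If $0<\varepsilon\le1/\sqrt2$ and λ = iτ with τ real and nonzero, then (2.1) has no localized solution.*

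**Proposition 5.** *If $\varepsilon\ge1/\sqrt2$ and Re λ ≥ 0, then (2.1) has no localized solution.*

*Proof of Theorem 1.* We first show that $\mathcal A$ has no spectrum in Re λ ≥ 0. For ε ≥ 1/√2 this follows from Lemma 3 and Proposition 5.

Given $\varepsilon_0<1/\sqrt2$, take $\mathcal I=[\varepsilon_0,1/\sqrt2]$. Translate U so that it first crosses −1 at x = 0. This crossing is transversal. The unstable manifold of the saddle depends continuously on ε, and the sink attracts a neighborhood uniformly for $\varepsilon\in\mathcal I$. Hence ε ↦ U is continuous in $L^\infty$, and $\mathcal A:H^3_\alpha\to L^2_\alpha$ is norm continuous in ε.

By Lemma 3 and Proposition 4, the boundary of the half-disc {Re λ ≥ 0, |λ| ≤ R} lies in the resolvent set for all $\varepsilon\in\mathcal I$. The associated Riesz projection is norm continuous and vanishes at ε = 1/√2. It therefore vanishes throughout $\mathcal I$.

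The resolvent of $\mathcal A$ thus exists and is bounded on the closed right half-plane. For a $C_0$ semigroup on a Hilbert space this implies exponential decay (the Gearhart–Prüss theorem [17]). This proves (b).

For (a), let Re λ ≥ 0 and λ ≠ 0. The limiting equations have no imaginary characteristic roots, so $\lambda-\mathcal L:H^3\to L^2$ is Fredholm [9, Ch. 3]. Its index is zero, because this set of λ is connected and the operator is invertible for large λ. If it were not invertible, (2.1) would have a nonzero solution z ∈ H³. Then h = z′ would solve (2.2) and annihilate the range of $\lambda-\mathcal A$, which is impossible. ∎

## 3. Estimates on the profile

Put V = U + 1 and G = 1 − U = 2 − V. Then V(−∞) = 2, V(+∞) = 0, and

$$V''+\varepsilon V'=f,\qquad f:=\tfrac12V^2-V=-\tfrac12VG.$$

Define

$$H=V'^2+V^2-\tfrac13V^3,\qquad E=H+\varepsilon VV'.$$

Differentiation gives

$$H'=-2\varepsilon V'^2,\qquad E'=-\varepsilon\big(E-\tfrac16V^3\big).\tag{3.1}$$

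In particular H < 4/3, so −1 < V < 2.

For the rest of this section let ε < 2, and place the first zero of V at x = 0. Let $y_0>0$ solve $y_0^2+\varepsilon y_0=1$, and set

$$y=G'/G,\qquad \beta=y_0^2\in(0,1).$$

Then $\varepsilon y_0=1-\beta$, and ε ≤ 1/√2 is equivalent to β ≥ 1/2. Also $y(-\infty)=y_0$, and

$$y'=\tfrac12V-y^2-\varepsilon y.\tag{3.2}$$

**Lemma 6 (the leading edge).** *On (−∞, 0] we have $0<y\le y_0$ and $0\le-y'\le G/6$. Moreover,*

$$y(0)^2+\varepsilon y(0)\le\frac{\beta}{1+2\beta},\qquad E(0)=V'(0)^2=4y(0)^2\le\frac{4\beta^2}{1+2\beta}.\tag{3.3}$$

*If β ≥ 1/2, then $y^2\ge\beta V/2$ on (−∞, 0].*

*Proof.* For x < 0 we have $(e^{\varepsilon x}G')'=\frac12e^{\varepsilon x}VG>0$, so y > 0 on (−∞, 0].

The function $J=G'^2-GG''=-G^2y'$ satisfies $J'+\varepsilon J=\frac12G^2G'$. Hence

$$J(x)=\frac12\int_{-\infty}^xe^{\varepsilon(s-x)}G^2G'\,ds>0 .$$

So y′ < 0 and $y\le y_0$. It follows that $e^{\varepsilon(s-x)}\le(G(s)/G(x))^{\varepsilon/y_0}$ for s ≤ x. Inserting this in the integral gives

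$$-y'\le\frac{G}{2(3+\varepsilon/y_0)}=\frac{\beta G}{2(1+2\beta)}\le\frac G6 .$$

At x = 0, this and (3.2) give the first inequality in (3.3). The second follows from $y^2+\varepsilon y\ge y^2(1+\varepsilon/y_0)=y^2/\beta$.

Finally let $\Delta=y^2-\beta V/2$ and c = 1 + 1/β. Using $2\varepsilon y\le(1-\beta)(1+y^2/\beta)$, we find

$$\Delta'=y\big(V-2y^2-2\varepsilon y+\tfrac12\beta G\big)\ge y\big((\beta-\tfrac12)G-c\Delta\big).$$

If β ≥ 1/2, then $G^c\Delta$ is nondecreasing. It vanishes at −∞, so Δ ≥ 0. ∎

For 0 ≤ a ≤ 2 define

$$\varphi(a)=\int_0^a\min\Big\{\frac1s,\ \frac{s}{(2-s)^2}\Big\}\,ds .$$

For 1 ≤ a ≤ 2 this equals 1 + log(a/2).

**Lemma 7 (the tail).** *Let ε ≤ 1/√2 and $k=\frac32(3\beta-1)$. There is $a_0\in(0,2)$ such that*

$$kE(0)>a_0^2\,\varphi(a_0),\tag{3.4}$$

*and such that, with $a(x)=a_0e^{-\varepsilon x/2}$,*

$$(\xi V+\eta V')^2\le(\xi^2-\varepsilon\xi\eta+\eta^2)\,a^2\qquad(x\ge0,\ \ \xi,\eta\in\mathbb R).\tag{3.5}$$

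*Proof.* Put $\theta=1-\varepsilon^2/4$ and $P(s)=\theta s^2-s^3/3$. Since $\varepsilon^2=(1-\beta)^2/\beta\le1-\beta$,

$$\theta-\tfrac23\beta\ \ge\ \frac{9-5\beta}{12}\ \ge\ \frac1{1+2\beta}.$$

The last inequality is equivalent to (1 − β)(10β − 3) ≥ 0. By (3.3), P(2β) ≥ E(0) > 0. Choose $a_0\in(0,2\beta]$ with $P(a_0)=E(0)$.

Write d = 1 − β ∈ (0, 1/2]. Then

$$\frac{kE(0)}{a_0^2}=k\Big(\theta-\frac{a_0}3\Big)\ge\frac{(3\beta-1)(9-5\beta)}8=1-\frac d4-\frac{15d^2}8>1-d-\frac{d^2}2 .$$

The last expression is at least $1+\log\beta=\varphi(2\beta)\ge\varphi(a_0)$. This proves (3.4).

By (3.1), the function D = P(a) − E satisfies

$$D'+\varepsilon D=\tfrac\varepsilon6(a^3-V^3),\qquad D(0)=0 .$$

Initially V < a. At a first point where V = a we would have D > 0. This contradicts $E=(V'+\varepsilon V/2)^2+P(V)\ge P(V)$. Hence V < a and E ≤ P(a) for all x ≥ 0. Consequently

$$V'^2+\varepsilon VV'+V^2=E+\tfrac13V^3\le\theta a^2 .$$

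The quadratic form on the left has determinant θ, and the Cauchy–Schwarz inequality for this form gives (3.5). ∎

## 4. The flux identity

Let τ be real and nonzero, and let z solve (2.1) with λ = iτ:

$$z'''=\varepsilon z''+(V-1)z'+i\tau z.\tag{4.1}$$

For complex numbers write $p\cdot q=\operatorname{Re}(\bar pq)$. Define

$$Y=\frac{\operatorname{Im}(\bar z'z'')}{\tau},\qquad N=|z|^2-2Y,\qquad W=\frac{V'z''-fz'}{i\tau},\qquad Z=W-Vz .$$

From (4.1) and f′ = (V − 1)V′ we obtain

$$Y'=\varepsilon Y+z\cdot z',\qquad N'=\varepsilon(N-|z|^2),\qquad W'=V'z,\qquad Z'=-Vz'.\tag{4.2}$$

Directly from the definitions,

$$z'\cdot W=V'Y,\qquad z''\cdot W=fY.\tag{4.3}$$

Set

$$b=9-2\varepsilon^2,\quad c_1=3V+2\varepsilon V',\quad c_2=2\varepsilon V'-(6-2\varepsilon^2)V,\quad c_3=3V'+\varepsilon(1+V)V,$$

and define the flux

$$F=|Z|^2+V^2Y+b|z''|^2-2c_1\,z\cdot z''+(b+c_2)|z'|^2+2\big((c_3-ib\tau)z\big)\cdot z'.\tag{4.4}$$

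**Lemma 8.** *Every solution of (4.1) satisfies*

$$F'=\varepsilon\big(2b|z''|^2+3V^2|z'|^2+V^2Y\big).\tag{4.5}$$

*Proof.* Let

$$\begin{aligned}
I_1&=|Z|^2+V^2Y,\\
I_2&=V\,z\cdot z''-(V'+\varepsilon V)\,z\cdot z'+V|z'|^2,\\
I_3&=|z''|^2+|z'|^2-2(i\tau z)\cdot z',\\
I_4&=V'\big(z\cdot z''-\tfrac12|z'|^2\big)-f\,z\cdot z' .
\end{aligned}$$

Using (4.1)–(4.3) and V″ + εV′ = f, we compute

$$\begin{aligned}
I_1'&=\varepsilon V^2Y+3V^2\,z\cdot z',\\
I_2'&=3V\,z'\cdot z''+\tfrac12V^2\,z\cdot z'-\varepsilon V|z'|^2,\\
I_3'&=2\varepsilon|z''|^2+2V\,z'\cdot z'',\\
I_4'&=-\tfrac12(3f-\varepsilon V')|z'|^2 .
\end{aligned}$$

Now

$$F=I_1-6I_2+bI_3-4\varepsilon I_4+2\varepsilon^2V|z'|^2 .$$

In F′ the terms in z·z′ cancel. The coefficient of V z′·z″ is $-18+2b+4\varepsilon^2=0$. The coefficient of |z′|² is $6\varepsilon(V+f)=3\varepsilon V^2$. ∎

## 5. Proof of Proposition 4

Let ε ≤ 1/√2, so that β ≥ 1/2 and 8 ≤ b < 9. Suppose z is a localized solution of (4.1). Then Y, N, W and F vanish at ±∞. By (4.2),

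$$e^{-\varepsilon x}N(x)=\varepsilon\int_x^\infty e^{-\varepsilon s}|z|^2\,ds>0 .$$

With a as in Lemma 7, it follows that

$$0<a^2N\le K:=a_0^2N(0)\qquad(x\ge0).\tag{5.1}$$

### Step 1: the gain across the leading edge

We show that

$$F(0)\ge kE(0)N(0).\tag{5.2}$$

On (−∞, 0] put q = z + W/G. Since $W/G=(\frac12Vz'-yz'')/(i\tau)$, the function q vanishes at −∞. From V′ = −Gy, (4.2) and (4.3),

$$q'+yq=z',\qquad yY=z'\cdot(z-q).\tag{5.3}$$

Define

$$\mu=\frac{V^2(1+kV/3)}{y},\qquad \Psi=F-kEN-\frac\varepsilon2\,\mu\,\big(|z|^2+|q|^2\big).$$

We have Ψ(−∞) = 0 and μ(0) = 0. So (5.2) will follow from Ψ′ ≥ 0.

By (3.1) and (4.2),

$$(EN)'=-\varepsilon\Big(\tfrac13V^3Y+\big(E-\tfrac16V^3\big)|z|^2\Big).$$

The coefficient of Y in (F − kEN)′/ε is therefore μy. Using (5.3), we obtain

$$\frac{\Psi'}\varepsilon=2b|z''|^2+\Big(k\big(E-\tfrac16V^3\big)-\tfrac12\mu'\Big)|z|^2+\Big[3V^2|z'|^2-2\mu\,q\cdot z'+\big(\mu y-\tfrac12\mu'\big)|q|^2\Big].$$

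Since V decreases on (−∞, 0], (3.1) gives

$$E(x)=\frac\varepsilon6\int_{-\infty}^xe^{\varepsilon(s-x)}V^3\,ds\ge\frac{V(x)^3}6 .$$

By Lemma 6, for x < 0,

$$-\frac{\mu'}{\mu}\ \ge\ \frac{2Gy}V+\frac{y'}y\ \ge\ \frac{2Gy}{V}-\frac{G}{6y}\ \ge\ 0 ,\tag{5.4}$$

where the last step uses y² ≥ V/4. Thus the coefficient of |z|² is nonnegative.

For the square bracket, Lemma 6 also gives

$$\frac{6y^2}V-\frac G4\ \ge\ 3\beta-\frac G4\ =\ 1+\frac{kV}3+\frac34(2\beta-1)G\ \ge\ 1+\frac{kV}3 .$$

Combining this with (5.4) and V + G = 2,

$$3V^2\big(\mu y-\tfrac12\mu'\big)\ \ge\ \frac{\mu V^2}{y}\Big(\frac{6y^2}V-\frac G4\Big)\ \ge\ \mu^2 .$$

So the bracket is nonnegative, and (5.2) is proved. Together with (3.4), it gives

$$F(0)>K\varphi(a_0).\tag{5.5}$$

### Step 2: the rate of loss in the tail

Fix a point x ≥ 0 at which F′ < 0. By (4.5), at this point V ≠ 0, Y < 0, and

$$2b|z''|^2+3V^2|z'|^2<V^2|Y|\le V^2|z'||z''|/|\tau| .$$

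The left side is at least $2\sqrt{6b}\,|V||z'||z''|$. Also |V| ≤ a by (3.5). Hence

$$3|z'|^2<|Y|,\qquad \tau^2<\frac{a^2}{24b},\qquad N=|z|^2+2|Y| .\tag{5.6}$$

Our first bound follows immediately from (4.5), (5.1) and (5.6):

$$-F'/\varepsilon\le V^2|Y|\le K/2.\tag{5.7}$$

For small a we need a better one. Three applications of (3.5) give

$$c_1^2\le ba^2,\qquad c_2^2\le4ba^2,\qquad c_3^2\le\big(9-\varepsilon^2(1+V)(2-V)\big)a^2\le9a^2 .$$

With (5.6), these imply

$$|c_3-ib\tau|^2\le10a^2,\qquad b+c_2+12a^2\ge b-2\sqrt b\,a+12a^2\ge\tfrac{11}{12}b\ge\tfrac{22}3 .$$

Again by (5.6),

$$V^2Y+\tfrac52a^2N=\tfrac52a^2|z|^2+(5a^2-V^2)|Y|\ge\tfrac52a^2|z|^2+12a^2|z'|^2 .$$

Inserting these bounds in (4.4),

$$F+\tfrac52a^2N\ \ge\ |Z|^2+\big(\sqrt b\,|z''|-a|z|\big)^2+\Big(\tfrac{22}3|z'|^2-2\sqrt{10}\,a|z||z'|+\tfrac32a^2|z|^2\Big).$$

The last bracket is nonnegative, because $\frac{22}3\cdot\frac32=11>10$. So $|Z|^2\le F+\frac52K$.

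Suppose in addition that F ≤ K/2 at this point. Since $V^2|z|^2\le a^2N\le K$,

$$|W|^2\le\big(|Z|+|V||z|\big)^2\le(\sqrt3+1)^2K<bK .$$

By (4.3), $V^2|Y|\le2|V||z''||W|/G$. Also G ≥ 2 − a > 0. Therefore

$$-\frac{F'}\varepsilon\ \le\ \frac{2|V|}G|z''||W|-2b|z''|^2\ \le\ \frac{V^2|W|^2}{2bG^2}\ \le\ \frac K2\,\frac{a^2}{(2-a)^2}\qquad\text{if }F\le \frac K2.\tag{5.8}$$

The resulting bounds on −F′ in (5.7) and (5.8) hold trivially at points where F′ ≥ 0.

### Step 3: the contradiction

On [0, ∞) let Φ = F/K − φ(a). Then

$$\Phi'=\frac{F'}K+\frac\varepsilon2\min\Big\{1,\ \frac{a^2}{(2-a)^2}\Big\}.$$

Put $\eta_0=\frac12-\varphi(1)=\log2-\frac12>0$. We claim that Φ′ ≥ 0 wherever $\Phi<\eta_0$. If a ≥ 1, this follows from (5.7). If a < 1, then F < K/2, and it follows from (5.8).

By (5.5), Φ(0) > 0. Hence $\Phi\ge\min\{\Phi(0),\eta_0\}>0$ on [0, ∞). But Φ → 0 at +∞. This contradiction proves Proposition 4. ∎

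## 6. Proof of Proposition 5

This range, ν ≤ 2, lies within the range treated in [1, 4]. We give a direct proof so that our theorems are independent of validated numerics.

Let z be localized, so that h = z′ ≠ 0 solves (2.2). For a weight σ > 0 that is bounded together with its derivatives,

$$2\operatorname{Re}\lambda\int\sigma|h|^2=-\int(3\sigma'+2\varepsilon\sigma)|h'|^2+\int(\sigma'''+\varepsilon\sigma''-U\sigma'+U'\sigma)|h|^2 .\tag{6.1}$$

It suffices to make the right side negative. If ε ≥ 2, then U′ ≤ 0, and σ = 1 does this.

Now let 1/√2 ≤ ε < 2, and take $\sigma=\exp(-\frac15\int_{-\infty}^xG)$. Using G″ + εG′ = G − G²/2, the right side of (6.1) becomes

$$-\int\sigma\Big(\big(2\varepsilon-\tfrac35G\big)|h'|^2+Q|h|^2\Big),\qquad Q=\frac{G^2}{250}(25-10\varepsilon+2G)-\Big(1-\frac{3G}{25}\Big)V' .$$

We show that both coefficients are positive.

**The size of the oscillations.** Put $d=\sqrt{1+\varepsilon^2}-\varepsilon$, so that d² < 0.268. Since β ≤ 1/2, (3.3) gives $y(0)^2+\varepsilon y(0)\le1/4$. Hence |V′(0)| ≤ d.

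Let $x_1>0$ be the first critical point of V, and write $V(x_1)=-m$. On $[0,x_1]$ we have $H\ge H(x_1)$, so $V'^2\ge m^2-V^2$. By (3.1),

$$d^2\ge H(x_1)+2\varepsilon\int_0^m\sqrt{m^2-s^2}\,ds\ge H(x_1)+1.11\,m^2,\qquad H(x_1)=m^2\big(1+\tfrac m3\big).$$

It follows that m < 0.35, and then that $H(x_1)\le0.502\,d^2<0.135$. Since H decreases,

$$-0.35<V<0.4\qquad(x\ge x_1).$$

In particular G < 2.35 everywhere, and $2\varepsilon-\frac35G>\sqrt2-1.41>0$.

**An upper bound for V′.** At the positive maximum of V′ we have εV′ = f. There V = −s with 0 < s < 0.35, and εV′ = s(1 + s/2). At that point,

$$0.502\,d^2\ge H=V'^2\Big(1+\varepsilon^2\frac{1+s/3}{(1+s/2)^2}\Big)\ge1.4\,V'^2 .$$

So V′ ≤ 0.6d everywhere.

Put κ = 2d/3. We claim that V′ ≤ κ(1 − V) for $x\ge x_1$. This is clear where V ≤ 0. Where V > 0, comparison of H with its value at the preceding zero of V gives $V'^2+\frac{13}{15}V^2\le(0.6d)^2$. Then

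$$V'+\kappa V\le0.6\,d\,\sqrt{1+\tfrac{15}{13}\kappa^2}<\kappa .$$

Since 4(1 − V) ≤ G², we conclude that V′ ≤ dG²/6 for $x\ge x_1$.

**Positivity of Q.** For $x\le x_1$ we have V′ ≤ 0, so Q > 0. For $x\ge x_1$ we have G > 1.6, and hence

$$250\,Q/G^2\ge28.2-10\varepsilon-34d .$$

The right side is concave in ε. It exceeds 3 at ε = 1/√2 and exceeds 0.1 at ε = 2. So Q > 0. ∎

This completes the proof of Theorem 1.

## 7. Proof of Theorem 2

Write ‖·‖ for the L² norm. Fix α as in Theorem 1(b), so small that $|U'|\le Ce^{-4\alpha|x|}$. As in [1, 4] we use a time-dependent shift. The function $u(x,t)=(U+v)(x-X(t),t)$ solves (1.2) exactly when

$$v_t=\mathcal Lv-vv_x+\dot X\,(U'+v_x).\tag{7.1}$$

We split v into a part that obeys a coercive energy estimate and a localized part to which Theorem 1 applies.

### The splitting

Set

$$[p]^2=\int e^{-4\alpha|x|}p^2,\qquad \chi=e^{-4\alpha|x|}-\tfrac12U',$$

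$$\ell(p)=\tfrac12\int\chi p,\qquad g(p)(x)=\int_{-\infty}^x\big(\chi p+\ell(p)U'\big).$$

The last integrand has total integral zero, because ∫U′ = −2. Thus $|g(p)(x)|\le Ce^{-2\alpha|x|}[p]$, and

$$|\ell(p)|+\|g(p)\|_\alpha\le C[p].\tag{7.2}$$

Consider the system

$$p_t=\mathcal Lp-\chi p-vv_x+\ell(p)v_x,\qquad w_t=\mathcal Aw+g(p),\qquad v=p+w_x,\tag{7.3}$$

with $p(0)=v_0:=u_0-U$ and w(0) = 0. Adding the first equation to the x-derivative of the second gives (7.1) with $\dot X=\ell(p)$.

The operator $\partial_t-\partial_x^3-\varepsilon\partial_x^2$ obeys the same energy estimates as the heat operator. Also $\|v^2\|\le C\|v\|^{3/2}\|v_x\|^{1/2}$, so the nonlinear terms, estimated in $L^2(0,T;H^{-1})$, gain a factor $T^{1/4}$. The usual contraction argument therefore gives a local solution

$$p\in C_tL^2\cap L^2_tH^1,\qquad w\in C_t(L^2_\alpha\cap H^1)\cap L^2_tH^2 .$$

It continues as long as $\|p\|+\|w\|_\alpha+\|w_x\|$ remains bounded. The same estimates give uniqueness for (1.2) in the stated class. The energy identities below are justified by mollification in x.

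### Global bounds

Theorem 1(b), Duhamel's formula and (7.2) bound $\sup_{t\le T}\|w\|_\alpha^2+\int_0^T\|w\|_\alpha^2\,dt$ by $C\int_0^T[p]^2dt$. Moreover,

$$\frac12\frac d{dt}\|w_x\|^2+\varepsilon\|w_{xx}\|^2=-\frac12\int U'w_x^2-\int g(p)\,w_{xx} .$$

Using $\|w_x\|^2\le\|w\|\|w_{xx}\|$, we obtain

$$\sup_{t\le T}\big(\|w\|_\alpha^2+\|w_x\|^2\big)+\int_0^T\|w_x\|_{H^1}^2\,dt\le C\int_0^T[p]^2\,dt,\tag{7.4}$$

with C independent of T.

By the choice of χ, and since $\int v^2v_x=0$,

$$\frac12\frac d{dt}\|p\|^2+\varepsilon\|p_x\|^2+[p]^2=\int w_x\,vv_x+\ell(p)\int p\,v_x .$$

The right side is at most $C(\|w_x\|_{H^1}\|v\|+[p]\,\|p\|)\,\|v_x\|$. Let

$$M(T)^2=\sup_{t\le T}\|p\|^2+\int_0^T\big(\|p_x\|^2+[p]^2\big)\,dt .$$

Integrating and using (7.4), we get $M^2\le C\|v_0\|^2+CM^3$. If $\|v_0\|$ is small, continuity in T gives $M\le C\|v_0\|$ for all T. The solution is therefore global, and

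$$\sup_{t\ge0}\|v\|^2+\int_0^\infty\omega(t)\,dt\le C\|v_0\|^2,\qquad \omega:=\|v_x\|^2+[v]^2+\dot X^2.\tag{7.5}$$

### Convergence in L²

We use a moving weight, in the spirit of Martel and Merle [12]. Let $\psi(r)=\frac12(1+\tanh\delta_1r)$ with $\delta_1>0$ small, and put

$$\phi(x,t)=\psi\big(\sqrt{1+x^2}+t/2-R\big).$$

By (7.1),

$$\frac d{dt}\int\phi v^2=\int(3\phi_x-2\varepsilon\phi)v_x^2+\int\big(\phi_t+U\phi_x+\varepsilon\phi_{xx}-\phi_{xxx}-U'\phi\big)v^2+\int\phi_x\big(\tfrac23v^3-\dot Xv^2\big).$$

We have U → ∓1 at ±∞ and $|\psi''|+|\psi'''|\le C\delta_1\psi'$. So, outside a bounded interval independent of t and R,

$$\phi_t+U\phi_x+\varepsilon\phi_{xx}-\phi_{xxx}\le-\tfrac14\psi' .$$

The second integral is therefore at most $-\frac14\int\psi'v^2+C[v]^2$.

For the third integral, use $|\phi_x|\le\psi'\le1$ together with

$$\tfrac23|v|^3+|\dot X|v^2\le\tfrac14v^2+C(v^6+\dot X^2v^2),\qquad \int v^6\le C\|v\|^4\|v_x\|^2 .$$

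Altogether $\frac d{dt}\int\phi v^2\le C\omega(t)$, with C independent of R. Since ϕ → 1 uniformly as t → ∞, for every $t_0\ge0$ we have

$$\limsup_{t\to\infty}\|v(t)\|^2\le\int\phi(x,t_0)\,v(x,t_0)^2\,dx+C\int_{t_0}^\infty\omega\,dt .$$

Let R → ∞ and then $t_0\to\infty$. By dominated convergence and (7.5), the right side tends to zero. ∎
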